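\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tm}{T_{\rm mix}}
\newcommand{\bp}{\bar p}
\newcommand{\bP}{\bar P}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\erf}{erf}

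\title[Exclusion on tori and networks]{Cutoff for the Simple Exclusion Process on Tori and on Arbitrary Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the simple exclusion process with $k\le n/2$ particles on a network with $n$ sites. On the torus $\bbZ_N^D$, for every $D$ and every $k$ tending to infinity, we prove cutoff at time $(8\pi^2)^{-1}N^2\log k$ with window $N^2$, and we compute the profile. On an arbitrary network we show that the mixing time equals an explicit one-particle time, up to $O(\log(n/k))$ relaxation times. At positive density, cutoff is therefore equivalent to the product condition, with no geometric assumption. It holds, with a Gaussian profile, on all transitive networks, including hypercubes and transitive expanders. We also prove Oliveira's conjecture for the exclusion process.
\end{abstract}

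\maketitle
\tableofcontents

\section{Introduction}

Lacoin \cite{Lac1} proved that the simple exclusion process with $k\to\infty$ particles on the circle $\bbZ_N$ reaches equilibrium at time $(8\pi^2)^{-1}N^2\log k$, within a window of order $N^2$. He conjectured that the same mixing time holds on tori of any dimension. We prove this for the whole range of $k$, by a method which also solves the cutoff problem at positive density on every finite graph.

\subsection{The process}

A \emph{network} is a set $V$ of $n\ge2$ sites with symmetric rates $c(x,y)\ge0$, $c(x,x)=0$, whose support is connected. It is \emph{transitive} if the permutations preserving $c$ act transitively on $V$. Let $\Omega$ be the set of $\eta\in\{0,1\}^V$ with $k$ particles. By particle-hole symmetry we assume $1\le k\le n/2$, and we set
$$\rho:=k/n,\qquad \sigma^2:=\rho(1-\rho)\in[\rho/2,\rho].$$
In the exclusion process $(\eta_t)$, the contents of each pair of sites $\{x,y\}$ are swapped at rate $c(x,y)$. Its equilibrium is the uniform measure $\mu$ on $\Omega$. Let $d^\chi(t)$ be the total variation distance between $\mu$ and the law of $\eta_t$ when $\eta_0=\chi$, and let
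$$d(t):=\max_{\chi\in\Omega}d^\chi(t),\qquad \Tm(\gep):=\inf\{t\ge0\ |\ d(t)\le\gep\}.$$
A sequence of such processes has \emph{cutoff} if $\Tm(\gep)\sim\Tm(1/4)$ for all $\gep\in(0,1)$.

A single particle has semigroup $P_t=e^{-tL}$, where $Lf(x)=\sum_yc(x,y)(f(x)-f(y))$. We call $\gl$ the smallest positive eigenvalue of $L$. With $J$ the matrix whose entries all equal $1/n$, we set
$$\bP_t:=P_t-J,\qquad p_t:=\bbE[\eta_t]=P_t\chi,\qquad \bp_t:=p_t-\rho .$$
Norms of vectors refer to the counting measure. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. Two one-particle times play a role:
\begin{equation}\label{times}
t_*:=\inf\{t\ge0\ |\ \|\bP_t\|_{\infty\to2}\le1\},\qquad t_\infty:=\inf\{t\ge0\ |\ \max_{x,y}P_t(x,y)\le 2/n\},
\end{equation}
where $\|\bP_t\|_{\infty\to2}:=\max\{\|\bP_tf\|\ |\ \|f\|_\infty\le1\}$.

\medskip

Let us review what is known. The order of the mixing time on tori was found by Morris \cite{Mor}, and the cutoff profile on the circle by Lacoin \cite{Lac2}. In dimension $D\ge2$, Chen \cite{Chen} recently obtained the profile when $\rho$ stays bounded away from zero. Independently, Hermon, Kozma and Salez \cite{HKS} proved cutoff at time $(2\gl)^{-1}\log n$ when $k=n^{1-o(1)}$ and $n\max_xP_{u/\gl}(x,x)$ stays bounded for every $u>0$. This covers tori, and they leave expanders and the hypercube open.

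For general networks, Oliveira \cite{Oli} conjectured that $k$ particles mix at most a constant factor more slowly than $k$ independent walks. Hermon and Pymar \cite{HP} verified this in several cases, and Alon \cite{Alon} proved that $\Tm(1/4)\le C\gl^{-1}\log n$ always holds. Cutoff on general networks has been characterized by Salez \cite{Sal} in the presence of reservoirs, that is, without the conservation law.

\subsection{The main results}

Let $\erf(z):=2\pi^{-1/2}\int_0^ze^{-y^2}\dd y$. Set $\kappa_D(0):=D$ and, for $\alpha\in(0,1/2]$,
$$\kappa_D(\alpha):=\sup\Big\{\sum_{l=1}^D\Big|\frac1\alpha\int_Ae^{2i\pi x_l}\dd x\Big|^2\ \Big|\ A\subset[0,1]^D\text{ of measure }\alpha\Big\}.$$
Taking for $A$ a slab shows that $4/\pi^2\le\kappa_D\le D$.

\begin{theorem}\label{torus}
Fix $D\ge1$ and consider $\bbZ_N^D$ with unit nearest-neighbor rates. If $k\to\infty$ and $k/N^D\to\alpha\in[0,1/2]$, then for every $s\in\bbR$
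$$\lim_{N\to\infty}d\Big(\frac{N^2}{8\pi^2}\log k+sN^2\Big)=\erf\Big(\frac12\sqrt{\frac{\kappa_D(\alpha)}{1-\alpha}}\;e^{-4\pi^2s}\Big).$$
\end{theorem}

By passing to subsequences, all the conclusions of \cite[Theorem 1.1]{Lac1} follow in every dimension and for every $k\to\infty$. The next result makes no assumption on the geometry.

\begin{theorem}\label{general}
There is an absolute constant $C$ such that for every network, every $k\le n/2$ and every $\gep\in(0,1)$,
\begin{equation}\label{main}
|\Tm(\gep)-t_*|\le\frac C\gl\log\frac{n}{k\,\gep(1-\gep)}.
\end{equation}
Moreover $2\gl t_*\le\log n$, and $2\gl t_*\ge\log n-1$ if the network is transitive.
\end{theorem}

\begin{rem}
The product condition $\gl\Tm(1/4)\to\infty$ is necessary for cutoff, since $d(t)\ge e^{-\gl t}/2$. When $\rho$ is bounded away from zero, \eqref{main} shows that it is also sufficient, that the cutoff occurs at $t_*$, and that the window is $O(1/\gl)$. Some restriction on $k$ is needed, as sufficiency fails for $k=1$ \cite[Chapter 18]{LPW}. For instance, on the hypercube $\{0,1\}^m$ with unit rates we obtain $\Tm(\gep)=m(\log2)/4+O(1)$ at positive density.
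\end{rem}

Theorem \ref{torus} will be deduced from a general statement on the profile.

\begin{theorem}\label{profile}
Consider a sequence of networks with $k\to\infty$, $k\le n/2$, such that
\begin{equation}\label{hyp}
\text{either}\quad {\rm(a)}\ \ \gl t_\infty=O(1),\qquad\text{or}\quad{\rm(b)}\ \ k/n^{8/9}\to\infty .
\end{equation}
For every fixed $R>0$, uniformly in $\chi\in\Omega$ and $t\ge\gl^{-1}(\frac12\log k-R)$,
\begin{equation}\label{gauss}
d^\chi(t)=\erf\Big(\frac{\|\bp_t\|}{\sqrt8\,\sigma}\Big)+o(1).
\end{equation}
If the networks are transitive, then $d(t)=\erf\big(\max_\chi\|\bp_t\|/(\sqrt8\sigma)\big)+o(1)$ uniformly in $t\ge0$, and there is cutoff with window $O(1/\gl)$.
\end{theorem}

Finally, let $T^{\rm RW}(\gep)$ be the mixing time of a single particle, and let $T^{\rm ind}$ be the $1/4$-mixing time of $k$ independent walks, viewed as a chain on $V^k$.

\begin{theorem}\label{oliveira}
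For every network, every $k\le n/2$ and every $\gep\in(0,1)$,
$$\Tm(\gep)\le T^{\rm RW}\Big(\frac\gep{4k}\Big)+\frac4\gl\log\frac{120k}{\gep^2}.$$
In particular $\Tm(1/4)\le CT^{\rm ind}$ for an absolute constant $C$.
\end{theorem}

\begin{rem}
We do not characterize cutoff on general networks when $k$ is a small power of $n$, and we do not claim that the exponent $8/9$ is optimal. Oliveira's conjecture was also formulated for labeled particles, about which we prove nothing.
\end{rem}

\subsection{Differences with the earlier approaches}

We expand the density of $\eta_t$ according to the degree. The component of degree $j$ relaxes at rate at least $j\gl/8$. Up to the constant, this is a theorem of Alon \cite{Alon}, which builds on \cite{HKS} and on the octopus inequality \cite{CLR}. Used from time zero, it loses a constant factor in the mixing time. We use it only during the last few relaxation times, so we must first show that at the conjectured time the component of degree $j$ has size at most $C^j$.

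On the torus, Chen \cite{Chen} achieves this by combining pair estimates with the strong Rayleigh property of \cite{BBL}. Our proof has the same outline, with two new estimates which are valid on every network. The first bounds each centered moment by a permanent built from the one- and two-point functions. Its proof is in the spirit of Gurvits' capacity method \cite{Gur}. The second controls the two-point function at time $t_*+1/\gl$ using only the definition of $t_*$.

\subsection{Organization of the paper}

Section \ref{lower} contains the lower bounds. In Section \ref{upper} we state the two estimates above and deduce Theorem \ref{general}; Theorem \ref{oliveira} is proved there too. The estimates are established in Sections \ref{secmom} and \ref{secpair}. Theorems \ref{profile} and \ref{torus} are proved in Section \ref{secprof}. Except in the proof of Theorem \ref{torus}, \emph{we rescale time so that $\gl=1$}.

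\section{Lower bound on the mixing time}\label{lower}

\subsection{The statement}

\begin{proposition}\label{low}
For all $t\ge0$ the following hold.
\begin{itemize}
\item[(i)] $d^\chi(t)\ge1-16\|p_t\|_\infty/\|\bp_t\|^2$.
\item[(ii)] $\max_{\chi\in\Omega}\|\bp_t\|\ge\frac\rho2\|\bP_t\|_{\infty\to2}$.
\item[(iii)] If the network is transitive, $\|\bP_t\|_{\infty\to2}\ge\sqrt{2n/\pi}\,e^{-t}$.
\end{itemize}
\end{proposition}

\subsection{Pair correlations}

Let $\cF_j$ be the space of real functions on the $j$-element subsets of $V$. For $a\in\cF_1=\bbR^V$ define $a^{(j)}\in\cF_j$ by $a^{(j)}(A):=\prod_{x\in A}a(x)$. Let $\tau_t$ be the random permutation obtained by composing the swaps made up to time $t$, so that $\eta_t=\tau_t\chi$. Permutations act isometrically on $\cF_j$, and $K_t:=\bbE[\tau_t]$ acts on $\cF_j$ as the symmetric semigroup of the exclusion process with $j$ particles.

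For $f\in\bbR^V$, the time derivative of $(P_tf)^{(2)}$ differs from the action of the two-particle generator only through the jumps of one particle onto the other. Duhamel's formula gives the classical identity (see \cite[Chapter VIII]{Lig})
\begin{equation}\label{duhamel}
(P_tf)^{(2)}-K_tf^{(2)}=\int_0^tK_{t-s}g_s\dd s\ \ge0,\qquad g_s(x,y):=c(x,y)(P_sf(x)-P_sf(y))^2.
\end{equation}
For $f=\chi$ the left-hand side is
$$\varphi_t(x,y):=-\cov(\eta_t(x),\eta_t(y)),\qquad x\ne y.$$
We regard $\varphi_t$ and $g_s$ as symmetric nonnegative matrices with zero diagonal. As the number of particles is fixed, the row sums of $\varphi_t$ are $p_t(1-p_t)$. Hence for $b\in\bbR^V$
\begin{equation}\label{var}
\var\langle b,\eta_t\rangle=\frac12\sum_{x,y}\varphi_t(x,y)(b(x)-b(y))^2\le2\sum_xp_t(x)(1-p_t(x))\,b(x)^2 .
\end{equation}
This holds for any number of particles, and also under $\mu$ (let $t\to\infty$).

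\subsection{Proof of Proposition \ref{low}}

For (i) we use a linear statistic, as in \cite{Wil}. The mean of $\langle\bp_t,\eta\rangle$ is $\|\bp_t\|^2$ at time $t$ and $0$ under $\mu$. By \eqref{var}, both variances are at most $2\|p_t\|_\infty\|\bp_t\|^2$. Chebyshev's inequality at the level $\|\bp_t\|^2/2$ gives (i).

If $\|f\|_\infty\le1$, the function $\rho(1+(f-Jf)/2)$ has values in $[0,1]$ and sum $k$. It is thus a convex combination of elements of $\Omega$, which gives (ii).

For (iii), let $\xi$ be a standard Gaussian vector in the eigenspace of $\gl$, of dimension $m$ say. By transitivity each coordinate has variance $m/n$. Thus $\bbE\|\xi\|_1=\sqrt{2nm/\pi}$, while $\bbE\|\xi\|\le\sqrt m$. Some nonzero eigenfunction $\xi$ therefore satisfies $\|\xi\|_1\ge\sqrt{2n/\pi}\|\xi\|$. We conclude with $\langle\bP_t\,\mathrm{sign}(\xi),\xi\rangle=e^{-t}\|\xi\|_1$. \qed

\section{Upper bound on the mixing time}\label{upper}

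\subsection{Expansion according to the degree}

Define $\partial:\cF_j\to\cF_{j-1}$ by $\partial F(B):=\sum_{x\notin B}F(B\cup\{x\})$. We call $F$ \emph{harmonic} if $\partial F=0$, and we let $\Pi$ be the orthogonal projection on harmonic functions. It commutes with permutations, hence with $K_t$. For $F\in\cF_j$ set $\widehat F(\eta):=\langle F,(\eta-\rho)^{(j)}\rangle$. If $F$ is harmonic, differentiation shows that $\widehat F$ does not change when $\rho$ is replaced by another constant.

We use the following standard facts \cite{Fil,FM}. The space $L^2(\mu)$ is the orthogonal sum over $0\le j\le k$ of the spaces $\{\widehat F\ |\ F\in\cF_j\text{ harmonic}\}$, and for such $F$
$$\mu(\widehat F^2)=\omega_j\|F\|^2,\qquad\omega_j:=\frac{(k)_j(n-k)_j}{(n)_{2j}},$$
where $(m)_j:=m(m-1)\cdots(m-j+1)$. Since $(m)_j\ge(m/e)^j$ for $j\le m$, we have $\omega_j\ge(\sigma/e)^{2j}$. Also $\omega_j\sim\sigma^{2j}$ when $j$ is fixed and $k\to\infty$.

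The next lemma is, up to the constant, a case of \cite[Theorem 1.7]{Alon}. A proof is given in the appendix.

\begin{lemma}\label{gap}
If $j\le n/2$ and $F\in\cF_j$ is harmonic, then $\|K_sF\|\le e^{-js/8}\|F\|$.
\end{lemma}

Let $\nu$ be a finite measure on $\Omega$, let $r$ be a constant, and put $M_j:=\nu\big((\eta-r)^{(j)}\big)$. Running the dynamics from $\nu$ for a time $s$ replaces $M_j$ by $K_sM_j$. Testing against each $\widehat F$, we see that the resulting measure has density $\sum_{j=0}^kf_j$ with respect to $\mu$, where $f_0=\nu(\Omega)$, the $f_j$ are orthogonal, and
\begin{equation}\label{expand}
f_j=\omega_j^{-1}\widehat{\Pi K_sM_j},\qquad\mu(f_j^2)\le\big(e^2\sigma^{-2}e^{-s/4}\big)^j\|M_j\|^2 .
\end{equation}

\subsection{Decomposition of the proof}

The first step reduces all moments to the first two.

\begin{proposition}\label{moments}
For all $t\ge0$, $r\in\bbR^V$, $j\ge0$ and $\Lambda>0$ with $\Lambda\ge\|\varphi_t\|$,
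$$\big\|\bbE\big[(\eta_t-r)^{(j)}\big]\big\|^2\le(e\Lambda)^j\exp\big(\|p_t-r\|^2/\Lambda\big).$$
\end{proposition}

The second step controls the two-point function.

\begin{proposition}\label{pair}
{\rm(i)} There is an absolute constant $C_0\ge1$ such that $\|\varphi_{t_*+1}\|\le C_0$ for every network and every $\chi$.

{\rm(ii)} Under the assumptions of Theorem \ref{profile}, for fixed $R,s>0$, uniformly in $\chi$ and $t\ge\frac12\log k-R$,
$$\|\bp_t\|_\infty=o(\rho),\qquad\|\varphi_t\|\le(10+o(1))\rho,\qquad\|\bp_{t-s}\|^2\le e^{4s}\|\bp_t\|^2+O(\rho).$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{general}]
We have $\|\bp_{t_*+1}\|\le1$. Apply \eqref{expand} to the law of $\eta_{t_*+1}$, and Proposition \ref{moments} with $r=\rho$ and $\Lambda=C_0$. By Cauchy--Schwarz,
$$4\,d(t_*+1+s)^2\le\sum_{j\ge1}\big(e^4C_0\sigma^{-2}e^{-s/4}\big)^j .$$
This gives the upper bound in \eqref{main}.

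A balanced $\pm1$-valued function shows that $\|\bP_0\|^2_{\infty\to2}\ge n-1/n>1$. Hence $t_*>0$, $\|\bP_{t_*}\|_{\infty\to2}=1$, and $\|\bP_{t_*-s}\|_{\infty\to2}\ge e^s$ for $0\le s\le t_*$. Proposition \ref{low} (i)--(ii) yields $d(t_*-s)\ge1-64\rho^{-2}e^{-2s}$, which gives the lower bound. The bounds on $t_*$ follow from $\|\bP_t\|_{\infty\to2}\le\sqrt ne^{-t}$ and Proposition \ref{low} (iii).
\end{proof}

\subsection{Proof of Theorem \ref{oliveira}}

Let $t:=T^{\rm RW}(\gep/4k)$ and $B:=\{x\ |\ p_t(x)>2\rho\}$. Then
$$\sum_{x\in B}p_t(x)\le2\sum_x(p_t(x)-\rho)_+\le\gep/2 .$$
Let $\nu$ be the law of $\eta_t$ restricted to the event that $B$ is empty of particles. The mass removed is at most $\gep/2$. Liggett's inequality \cite[Chapter VIII]{Lig} states that $\bbE[\eta_t^{(j)}]\le p_t^{(j)}$. With $r=0$ we thus have $0\le M_j\le(2\rho)^j$, so that $\|M_j\|^2\le n^j(2\rho)^{2j}=(4k\rho)^j$. By \eqref{expand},
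$$d(t+s)\le\frac\gep2+\frac12\Big(\sum_{j\ge1}\big(8e^2ke^{-s/4}\big)^j\Big)^{1/2},$$
which is at most $\gep$ for $s=4\log(120k/\gep^2)$.

Let now $\delta\le1/4$ be the worst-case distance to equilibrium of one walk at time $T:=T^{\rm ind}$. Start $k$ independent walks from the worst site and count those lying in a set which realizes $\delta$. Chebyshev's inequality gives $1/4\ge1-2/(k\delta^2)$. Hence
$$e^{-T}\le2\delta\le\min(1/2,4/\sqrt k)\le(2k)^{-1/7}.$$
Thus $\log(2k)\le7T$. By submultiplicativity of the distance, we also have $T^{\rm RW}(1/16k)\le28T$. The second claim follows. \qed

\section{Proof of Proposition \ref{moments}}\label{secmom}

Set $a:=p_t-r$ and $\Phi:=\varphi_t+\mathrm{diag}(a^2)$. For $A\subset V$, let $\Phi_A$ be the corresponding principal submatrix and $M(A):=\bbE\prod_{x\in A}(\eta_t(x)-r(x))$.

\begin{lemma}\label{perm}
For every $A\subset V$ we have $M(A)^2\le e^{|A|}\per\Phi_A$.
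\end{lemma}

\begin{proof}
By \cite[Section 5]{BBL}, the law of $\eta_t$ is strongly Rayleigh: the polynomial $\bbE\prod_xz_x^{\eta_t(x)}$ does not vanish when all the $z_x$ have positive imaginary part. By Hurwitz's theorem this remains true after setting $z_x=1$ for $x\notin A$. Let $j:=|A|\ge1$, $v\in(0,\infty)^A$, and
$$H(z):=\bbE\prod_{x\in A}\big(1+zv_x(\eta_t(x)-r(x))\big)=\prod_{x\in A}(1-zv_xr(x))\cdot\bbE\prod_{x\in A}\Big(\frac{1+zv_x(1-r(x))}{1-zv_xr(x)}\Big)^{\eta_t(x)}.$$
The fractions are real M\"obius maps of determinant $v_x>0$, so they preserve the upper half-plane. The real polynomial $H$ therefore has only real roots, and $H(z)=\prod_{i=1}^j(1+\zeta_iz)$ with real, possibly zero, $\zeta_i$. Comparing coefficients,
$$\prod_i\zeta_i=M(A)\prod_xv_x,\qquad\sum_i\zeta_i^2=H'(0)^2-H''(0)=\langle v,\Phi_Av\rangle .$$
The inequality between arithmetic and geometric means gives
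\begin{equation}\label{amgm}
M(A)^2\prod_xv_x^2\le\big(\langle v,\Phi_Av\rangle/j\big)^j .
\end{equation}
This remains true if we add $\delta>0$ to each entry of $\Phi_A$. Letting $\delta\to0$ at the end, we may assume that all entries are positive. Then $\langle v,\Phi_Av\rangle$ has a minimizer on $\{\prod_xv_x=1\}$, at which $v_x(\Phi_Av)_x$ does not depend on $x$. After rescaling $v$, the matrix $(v_x\Phi(x,y)v_y)_{x,y\in A}$ is doubly stochastic, and the right-hand side of \eqref{amgm} equals one. By the van der Waerden inequality \cite{Ego,Fal}, a doubly stochastic $j\times j$ matrix has permanent at least $j!/j^j\ge e^{-j}$. Thus $\per\Phi_A\prod_xv_x^2\ge e^{-j}$, and the lemma follows.
\end{proof}

Decompose permutations into cycles. The series $\sum_Az^{|A|}\per\Phi_A$ becomes a sum over collections of disjoint cycles, with nonnegative weights. The cycles of length one have total weight $\|a\|^2$. Those of length $l\ge2$ have total weight at most $\tr(\varphi_t^l)/l\le\Lambda^l/l$. Dropping the disjointness constraint, the series is dominated coefficientwise by
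$$\exp\Big(z\|a\|^2+\sum_{l\ge1}\frac{(z\Lambda)^l}l\Big)=\frac{e^{z\|a\|^2}}{1-z\Lambda}.$$
The coefficient of $z^j$ here is at most $\Lambda^je^{\|a\|^2/\Lambda}$. Together with Lemma \ref{perm}, this proves the proposition. \qed

\section{Proof of Proposition \ref{pair}}\label{secpair}

\subsection{Reduction to one-particle quantities}

For $h\in\bbR^V$ and $u\ge0$ set
$$\cN_u(h):=\Big(\sum_xh(x)^2\bP_{4u}(x,x)\Big)^{1/2}.$$
This is a seminorm, monotone in $|h|$, and $\cN_u(h)\le e^{-2u}\|h\|$.

\begin{lemma}\label{blocks}
Let $0=s_0<\dots<s_m=T$ and $h_i:=P_{s_i-s_{i-1}}(\bp_{s_{i-1}}^2)$. Then
$$\|\varphi_T\|\le4\|p_T\|_\infty+2\sum_{i=1}^m\cN_{T-s_i}(h_i).$$
\end{lemma}

\begin{proof}
Let $a\ne b$ be sites and $z>0$. For $f=z\ind_a+z^{-1}\ind_b$, the function $f^{(2)}$ is the indicator of the pair $\{a,b\}$. By \eqref{duhamel}, $K_u(\{x,y\},\{a,b\})\le P_uf(x)P_uf(y)$. Optimizing over $z$ gives
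$$K_u(\{x,y\},\{a,b\})\le2\big(P_u(x,a)P_u(y,b)+P_u(x,b)P_u(y,a)\big).$$
Now use \eqref{duhamel} with $f=\chi$. We obtain, entrywise, $0\le\varphi_T\le2\psi$, where
$$\psi:=\sum_iP_{T-s_i}W_iP_{T-s_i},\qquad W_i:=\int_{s_{i-1}}^{s_i}P_{s_i-r}\,g_r\,P_{s_i-r}\dd r .$$
A direct computation gives $(\partial_r+L)(\bp_r^2)=-g_r\ind$. Hence $W_i\ind=h_i-\bp_{s_i}^2\le h_i$, and
$$\psi\ind=P_T(\bp_0^2)-\bp_T^2=p_T(1-p_T).$$
Thus $\|J\psi\|=\|\psi J\|\le\|p_T\|_\infty$, and so $\|\psi\|\le2\|p_T\|_\infty+\sum_i\|\bP_{T-s_i}W_i\bP_{T-s_i}\|$.

Let $H_i:=\mathrm{diag}(h_i)$. As $W_i$ is symmetric and nonnegative with row sums at most $h_i$, both $H_i+W_i$ and $H_i-W_i$ are positive semidefinite. The same holds after multiplying them on both sides by $\bP_u$. The product of two positive semidefinite matrices has nonnegative trace, so
$$\|\bP_uW_i\bP_u\|^2\le\|\bP_uH_i\bP_u\|^2=\sum_{x,y}h_i(x)h_i(y)\bP_{2u}(x,y)^2\le\cN_u(h_i)^2 .\qedhere$$
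\end{proof}

We also need the quantity $Z(w):=\|\bp_w\|_4^4$. From $4(a-b)(a^3-b^3)\ge3(a^2-b^2)^2$, a case of the Stroock--Varopoulos inequality, we get
\begin{equation}\label{SV}
Z'(w)=-4\langle\bp_w^3,L\bp_w\rangle\le-3\langle\bp_w^2,L\bp_w^2\rangle .
\end{equation}

\subsection{Proof of (ii)}

Assume (a) and write $\theta:=t_\infty$. Since $\bP_r$ is positive semidefinite, for $r\ge\theta$ we have $|\bP_r(x,y)|\le\max_z\bP_r(z,z)\le e^{\theta-r}/n$. Therefore
\begin{equation}\label{sup}
\|\bp_r\|_\infty\le\rho e^{\theta-r}.
\end{equation}
For $r\ge\frac12\log k-O(1)$ this gives $\|\bp_r\|_\infty=O(\rho/\sqrt k)$ and $\|\bp_r\|^2=O(\rho)$, which proves the first and third claims. Apply Lemma \ref{blocks} to the subdivision $0<t-\theta<t$. We have $h_1\le p_{t-\theta}+\rho^2\le3\rho$ and $\tr\bP_{4\theta}\le1$, so $\cN_\theta(h_1)\le3\rho$. Moreover $\cN_0(h_2)\le\sqrt n\|\bp_{t-\theta}\|_\infty^2=O(\rho/\sqrt n)$. The second claim follows.

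Assume (b), which means that $k^{-1/8}=o(\rho)$. By \eqref{SV} and the Poincar\'e inequality, $Z'\le-3(Z-\|\bp_w\|^4/n)$. Since $Z(0)\le k$ and $\|\bp_w\|^4/n\le ke^{-4w}$, integration gives $Z(w)\le4ke^{-3w}$. Thus $\|\bp_t\|_\infty\le Z(t)^{1/4}=O(k^{-1/8})$. Apply Lemma \ref{blocks} with the subdivision points $t,t-1,t-2,\dots$. As $\|h_i\|^2\le Z(s_{i-1})$, the sum appearing there is at most
$$\sum_{u\ge0}2\sqrt k\,e^{-3(t-u-1)/2}e^{-2u}=O(k^{-1/4})=o(\rho).$$
Finally, separating the eigenvalues of $L$ below and above $2$,
$$\|\bp_{t-s}\|^2\le e^{4s}\|\bp_t\|^2+ke^{-4(t-s)},$$
and the last term is $O(1/k)=O(\rho)$. \qed

\subsection{Proof of (i)}

Write $t:=t_*$ and $\beta:=(\log n)/(2t)\ge1$. We have $|\bp_w|\le1$. The function $w\mapsto\|\bp_w\|^2$ is log-convex, at most $n$ at $0$ and at most $1$ at $t$. Hence
\begin{equation}\label{l2}
\|\bp_w\|^2\le ne^{-2\beta w}=e^{2\beta(t-w)},\qquad0\le w\le t .
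\end{equation}
The fourth moment decays slightly faster. Define $\gamma$ by $(1-\gamma)^{-1}:=2(1-e^{-7/10})$. We have $\gamma\in(0,1)$ because $7/10>\log2$.

\begin{lemma}\label{l4}
For $0\le w\le t/2$ we have $Z(w)\le20\,ne^{-2\beta w/(1-\gamma)}$.
\end{lemma}

\begin{proof}
Let $y=y(w):=e^{-7w/(5t)}$. By convexity $y\le1-w/((1-\gamma)t)$ on $[0,t/2]$, so it suffices to show that $Z(w)<20n^y$ on this interval. This is true at $w=0$. Suppose that equality first occurs at $w$. Put $f:=\bp_w^2$ and $m:=\|f-Jf\|^2=Z(w)-\|\bp_w\|^4/n$. By \eqref{l2}, $\|\bp_w\|^4/n\le n^{1-2w/t}\le n^y$, so $m\ge19n^y$. Since $\|f\|_\infty\le1$, the definition of $t$ and Jensen's inequality for the spectral measure of $f-Jf$ give
$$1\ge\|\bP_tf\|^2\ge m\exp\big(-2t\langle f,Lf\rangle/m\big).$$
By \eqref{SV},
$$Z'(w)\le-\frac{3m\log m}{2t}\le-\frac{57}{2t}\,n^yy\log n<-\frac{28}t\,n^yy\log n=\frac{\mathrm d}{\mathrm dw}(20n^y).$$
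This contradicts the choice of $w$.
\end{proof}

We apply Lemma \ref{blocks} with $T=t+1$ and the subdivision points $T-u$, $u=0,1,2,\dots$. Averaging $\|\bP_tf\|^2\le1$ over random signs $f$ gives $\tr\bP_{2t}\le1$. Since $h_i\le1$, a block with right endpoint $T-u$, $u\ge t/2$, has $\cN_u(h_i)\le(\tr\bP_{4u})^{1/2}\le e^{t-2u}$. These terms have a bounded sum. For the other blocks, it is enough to prove that for $0\le u<t/2$ and $s:=t-u$,
\begin{equation}\label{goal}
\cN_u\big(P_1(\bp_s^2)\big)\le3e^{-(t-2u)/2}+10e^{-\gamma u/6}.
\end{equation}
The next lemma is where the definition of $t_*$ enters. It limits the number of sites at which the density is far from $\rho$ and the return probability is large.

\begin{lemma}\label{trap}
Let $\Psi:[-1,1]\to[0,b]$ be convex, $h:=P_1\Psi(\bp_s)$ and $0\le w\le s$. Then
$$\sum_xh(x)^2P_{2(u+w)}(x,x)\le b^2+\frac2n\|\Psi(\bp_s)\|_1\|\Psi(\bp_w)\|_1 .$$
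\end{lemma}

\begin{proof}
Let $G:=P_{u+w}h$. As $h\ge0$, the left-hand side is at most $\langle h,P_{2(u+w)}h\rangle=\|G\|^2$. By Jensen's inequality $\Psi(\bp_s)\le P_{s-w}\Psi(\bp_w)$, so that
$$0\le G\le P_{t+1}\Psi(\bp_w)=\tfrac1n\|\Psi(\bp_w)\|_1+\bP_{t+1}\Psi(\bp_w).$$
The last function has Euclidean norm at most $b$. Taking the scalar product with $G$,
$$\|G\|^2\le\tfrac1n\|\Psi(\bp_s)\|_1\|\Psi(\bp_w)\|_1+b\|G\|,$$
and we conclude with $b\|G\|\le(b^2+\|G\|^2)/2$.
\end{proof}

To prove \eqref{goal} we treat small and large values of $\bp_s$ separately. Set
$$v:=\min\big(t-2u,\gamma u/(3\beta)\big),\qquad\delta:=e^{-\beta v}.$$
Let $\Psi_1(y):=y^2$ for $|y|\le\delta$ and $\Psi_1(y):=2\delta|y|-\delta^2$ otherwise, and let $\Psi_2(y):=y^4$. Both are convex, and on $[-1,1]$
$$\Psi_1(y)\le\min(y^2,2\delta),\qquad y^2\le\Psi_1(y)+\delta^{-2}\Psi_2(y).$$

Consider $h:=P_1\Psi_1(\bp_s)$. Lemma \ref{trap} with $w=u+v\le s$, together with \eqref{l2}, gives
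$$\sum_xh(x)^2P_{4u+2v}(x,x)\le4\delta^2+2e^{-2\beta v}=6\delta^2 .$$
Separating the eigenvalues of $L$ below and above $\beta/2$, we have
$$\bP_{4u}(x,x)\le e^{\beta v}P_{4u+2v}(x,x)+e^{-2\beta u}.$$
Moreover $\|h\|^2\le2\delta\|\bp_s\|^2\le2\delta e^{2\beta u}$. Altogether $\cN_u(h)^2\le8\delta$.

Consider next $h':=P_1\Psi_2(\bp_s)$ and $w=(1-\gamma)u$. We have $Z(s)\le\|\bp_s\|^2\le e^{2\beta u}$, and $Z(w)\le20ne^{-2\beta u}$ by Lemma \ref{l4}. The right-hand side in Lemma \ref{trap} is thus at most $41$. Since $\bP_{4u}(x,x)\le e^{-2\gamma u}P_{2(u+w)}(x,x)$, we get $\cN_u(h')\le7e^{-\gamma u}$.

The left-hand side of \eqref{goal} is therefore at most $3\sqrt\delta+7\delta^{-2}e^{-\gamma u}$. As $\delta=\max(e^{-\beta(t-2u)},e^{-\gamma u/3})$ and $\beta\ge1$, this proves \eqref{goal}. \qed

\section{The Gaussian profile}\label{secprof}

\subsection{A decoupling estimate}

For $F\in\cF_i$ and $G\in\cF_l$ define $F*G\in\cF_{i+l}$ by
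$$(F*G)(A):=\sum_{B\subset A,\ |B|=i}F(B)G(A\setminus B).$$
This product is commutative and associative, and it is preserved by permutations. We have $a^{(j)}=a^{*j}/j!$ and, by Cauchy--Schwarz, $\|F*G\|^2\le\binom{i+l}i\|F\|^2\|G\|^2$. The adjoint of $\partial$ is $G\mapsto\ind*G$, so the kernel of $\Pi$ is an ideal, and
\begin{equation}\label{ideal}
\Pi(F*G)=\Pi(F*\Pi G).
\end{equation}

\begin{lemma}\label{decouple}
For $q\in\bbR^V$ and $G\in\cF_l$,
$$\|K_s(q*G)-P_sq*K_sG\|^2\le2(l+1)\|q\|_\infty^2\|G\|^2 .$$
\end{lemma}

\begin{proof}
The function $q$ is a convex combination of functions $\|q\|_\infty(2\chi-1)$ with $\chi\in\{0,1\}^V$. By \eqref{var} and the convexity of the variance, $\var\langle b,\tau_sq\rangle\le2\|q\|_\infty^2\|b\|^2$ for all $b\in\bbR^V$. By duality, every random variable $X$ satisfies
$$\sum_x\cov(\tau_sq(x),X)^2\le2\|q\|_\infty^2\bbE[X^2].$$
The difference to be bounded takes at $A$ the value $\sum_{x\in A}\cov\big(\tau_sq(x),\tau_sG(A\setminus\{x\})\big)$. Apply Cauchy--Schwarz to this sum, then the last display with $X=\tau_sG(B)$, and sum over $B$.
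\end{proof}

\subsection{Proof of Theorem \ref{profile}}

It suffices to prove \eqref{gauss} along any sequence of admissible pairs $(\chi,t)$ for which $\|\bp_t\|/\sigma$ has a limit $a\in[0,\infty]$. If $a=\infty$, it follows from Proposition \ref{low} (i), because $\|p_t\|_\infty\le2\rho$ eventually. Assume $a<\infty$, and let $f=\sum_jf_j$ be the density of $\eta_t$, expanded as in \eqref{expand}. For any fixed $s>0$, Proposition \ref{pair} (ii) shows that $q:=\bp_{t-s}$ satisfies, eventually,
\begin{equation}\label{early}
\|q\|_\infty=o(\sigma^2),\qquad\|q\|=O(\sigma),\qquad\|\varphi_{t-s}\|\le22\sigma^2 .
\end{equation}

\emph{Step 1: high degrees.} Take $s=28$. Apply Proposition \ref{moments} at time $t-s$ with $r=\rho$ and $\Lambda=22\sigma^2$, and then \eqref{expand}. Since $22e^{-4}<1/2$, we obtain
\begin{equation}\label{tail}
\mu(f_j^2)=O(2^{-j})\quad\text{uniformly in }j .
\end{equation}

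\emph{Step 2: fixed degree.} Fix $j\ge1$ and $s>0$. Let
$$M_j:=\bbE[(\eta_t-\rho)^{(j)}],\qquad U_l:=\bbE[(\eta_{t-s}-p_{t-s})^{(l)}].$$
Proposition \ref{moments} with $r=p_{t-s}$ gives $\|U_l\|\le(8\sigma)^l$. Note that this bound does not depend on $s$. Write $\eta_{t-s}-\rho=q+(\eta_{t-s}-p_{t-s})$ and apply Lemma \ref{decouple} repeatedly. By \eqref{early},
$$M_j=\sum_{l=0}^jK_s\big(q^{(j-l)}*U_l\big)=\sum_{l=0}^j\bp_t^{(j-l)}*K_sU_l+o(\sigma^j),$$
where the error is measured in norm. For $l\ge1$, Lemma \ref{gap} gives $\|\Pi K_sU_l\|\le e^{-s/8}(8\sigma)^l$. By \eqref{ideal},
$$\limsup\ \sigma^{-j}\big\|\Pi(M_j-\bp_t^{(j)})\big\|\le C(j,a)e^{-s/8}.$$
As $s$ is arbitrary, the left-hand side is zero. Put $b:=\bp_t/\sigma^2$, so that $\sum_xb(x)=0$, $\|b\|_\infty\to0$ and $\sigma\|b\|\to a$. Since $\omega_j\sim\sigma^{2j}$, we have shown that $f_j-\widehat{\Pi b^{(j)}}\to0$ in $L^2(\mu)$.

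We now remove the projection. Let $F:=b^{(j)}-\Pi b^{(j)}$. On $\cF_{j-1}$ one has $\partial\partial^*=\partial^*\partial+(n-2j+2)$, so $\|F\|^2\le\|\partial b^{(j)}\|^2/(n-2j+2)$. Also $\partial b^{(j)}(B)=-b^{(j-1)}(B)\sum_{x\in B}b(x)$, whose norm is at most $j\|b\|_\infty\|b\|^{j-1}=o(\sigma^{1-j})$. Under the product Bernoulli measure of density $\rho$, the function $\widehat F$ has second moment $\sigma^{2j}\|F\|^2$. That measure gives $\Omega$ probability at least $1/(n+1)$. Hence $\mu(\widehat F^2)\to0$, and
\begin{equation}\label{fixed}
f_j-\widehat{b^{(j)}}\to0\quad\text{in }L^2(\mu).
\end{equation}

\emph{Step 3: the limit.} The function $\widehat{b^{(j)}}$ is the $j$-th elementary symmetric polynomial of the variables $Y_x:=b(x)(\eta(x)-\rho)$. Under $\mu$, the sum $\sum_xY_x$ converges in law to $a\xi$, with $\xi$ standard Gaussian. For $a=0$ this follows from \eqref{var}. For $a>0$ it is the central limit theorem for sampling without replacement \cite{Haj}, whose Lindeberg condition holds because $\|b\|_\infty\to0$.

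The sum $\sum_xY_x^2$ is affine in $\eta$. It has mean $\sigma^2\|b\|^2$ and, by \eqref{var}, variance at most $2\sigma^2\|b\|_4^4\to0$. It therefore tends to $a^2$ in probability, and the higher power sums tend to $0$. By Newton's identities and \eqref{fixed}, any finite family of the $f_j$ converges jointly in law to the corresponding Taylor coefficients of $z\mapsto e^{za\xi-z^2a^2/2}$. By \eqref{tail}, $f$ is bounded in $L^2(\mu)$ and converges in law to $e^{a\xi-a^2/2}$. Thus
$$d^\chi(t)=\tfrac12\mu(|f-1|)\longrightarrow\tfrac12\bbE\big|e^{a\xi-a^2/2}-1\big|=\erf(a/\sqrt8),$$
which proves \eqref{gauss}.

\medskip

In the transitive case, let $m(t):=\max_\chi\|\bp_t\|/\sigma$. Proposition \ref{low} gives $m(t)^2\ge ke^{-2t}/(2\pi)$. At time $\frac12\log k-R$ with $R$ large, both $d$ and $\erf(m/\sqrt8)$ are therefore close to one. Both are non-increasing, so the approximation holds uniformly in $t\ge0$. Finally $m(t+s)\le e^{-s}m(t)$. The transition thus takes place within $O(1)$ of the time at which $m=1$, and this time tends to infinity. \qed

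\subsection{Proof of Theorem \ref{torus}}

We return to the original time scale. By Fourier analysis on $\bbZ_N^D$, we have $\gl=2-2\cos(2\pi/N)$ and $t_\infty=O(N^2)$, so (a) holds. For $N\ge4$, the eigenspace of $\gl$ is spanned by the functions $e^{\pm2i\pi x_l/N}$, $1\le l\le D$, and the other positive eigenvalues are at least $2\gl$.

At the time $t$ of the theorem, $e^{-2\gl t}\sim k^{-1}e^{-8\pi^2s}$. By \eqref{sup} we have $\|\bp_{t_\infty}\|^2\le k\rho$. The higher eigenvalues thus contribute at most $e^{-4\gl(t-t_\infty)}k\rho=o(\rho)$ to $\|\bp_t\|^2$. Hence, uniformly in $\chi$,
$$\frac{\|\bp_t\|^2}{\sigma^2}=\frac{2e^{-8\pi^2s}}{1-\alpha}\sum_{l=1}^D\Big|\frac1k\sum_x\chi(x)e^{2i\pi x_l/N}\Big|^2+o(1).$$
The maximum over $\chi$ of the sum over $l$ tends to $\kappa_D(\alpha)$. For $\alpha>0$, identify $\chi$ with a union of $k$ cubes of side $1/N$, and note that every set of measure $\alpha$ is a limit in measure of such unions. For $\alpha=0$, the trivial bound $D$ is attained in the limit by placing all particles in a box of side $o(N)$. The result now follows from \eqref{gauss}. \qed

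\appendix

\section{Proof of Lemma \ref{gap}}

Fix a harmonic $F\in\cF_j$. Let $e_{xy}:=\langle F,F-(xy)F\rangle$, where $(xy)$ is the transposition and $e_{xx}=0$. For a symmetric matrix $Q$ set $\cE_Q:=\sum_{\{x,y\}}Q(x,y)e_{xy}$. We must show that $\cE_c\ge j\|F\|^2/8$.

The octopus inequality \cite{CLR} states that for every site $x$ and all nonnegative weights $(q_y)_{y\ne x}$,
$$\sum_{\{y,z\}\not\ni x}q_yq_ze_{yz}\le\Big(\sum_{y\ne x}q_y\Big)\sum_{y\ne x}q_ye_{xy}.$$
Let $Q$ be symmetric and stochastic. Take $q_y=Q(x,y)$, add $Q(x,x)\sum_yQ(x,y)e_{xy}$ to both sides, and sum over $x$. This gives $\cE_{Q^2}\le2\cE_Q$. Therefore $\cE_{P_t}\le2^m\cE_{P_{t2^{-m}}}$, which tends to $t\cE_c$ as $m\to\infty$. This comparison is \cite[Proposition 3]{HKS}; see also \cite{AK}.

Now take $Q:=P_3$, which satisfies $\langle f,Qf\rangle\le\langle f,\ind\rangle^2/n+e^{-3}\|f\|^2$. For $|B|=j-1$ let $F_B(x):=F(B\cup\{x\})$ if $x\notin B$, and $F_B(x):=0$ otherwise. Then $\langle F_B,\ind\rangle=0$ and $\sum_B\|F_B\|^2=j\|F\|^2$. Consequently
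$$\cE_Q=\sum_AF(A)^2\big(j-\langle\ind_A,Q\ind_A\rangle\big)-\sum_B\sum_{x\ne y}Q(x,y)F_B(x)F_B(y)\ge j\Big(1-\frac jn-2e^{-3}\Big)\|F\|^2 .$$
For $j\le n/2$ this gives $3\cE_c\ge\frac25j\|F\|^2$, which is enough. \qed

\end{document}
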